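\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=cyan]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\tOmega}{\widetilde{\Omega}}
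\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\length}{length}
\begin{document}

\title{De Rham cohomology in families over the Witt vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the degrees in which the mod $p$ de Rham Betti numbers of a smooth proper family must be constant if the family lifts, along with its smooth base, to the Witt vectors. Deligne and Illusie proved constancy in degrees less than $p$. For every prime $p$, we construct a projective family of relative dimension $p+1$ whose $p$-th Betti number jumps. In particular, the Gauss--Manin sheaves of a liftable family need not be locally free, and crystalline torsion is not a deformation invariant over the Witt vectors.
\end{abstract}

\maketitle
\tableofcontents

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, we write $W=W(k)$ and $W_2=W/p^2$, and a subscript $0$ on a scheme or morphism denotes reduction modulo $p$. For a smooth $k$-scheme $Y$, we set $b_i(Y)=\dim H^i_{\dR}(Y/k)$ and $h^{a,b}(Y)=\dim H^b(Y,\Omega^a_Y)$.

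\section{Introduction}

In characteristic $0$, the de Rham Betti numbers and the Hodge numbers are locally constant in a smooth proper family \cite{Del}. For the Betti numbers, one only needs to know that a coherent sheaf with a connection is locally free. This argument breaks down in characteristic $p$, where $k[t]/t^p$ carries a connection. Nevertheless, Deligne and Illusie \cite[\S 4.1]{DI} showed that if $f:X\to S$ is smooth and proper and $S$ is smooth over $W_2$, then two features of characteristic $0$ survive for $f_0$ in degrees less than $p$: the Hodge--de Rham spectral sequence degenerates, and the Betti and Hodge numbers of the fibres are locally constant. Petrov \cite{Pet} has shown that degeneration can fail in degree $p$. The purpose of this paper is to decide whether the restriction on the degree is also needed for constancy. We find that it is, and that it is optimal. Namely, the function $s\mapsto b_i(X_s)$ on $S_0(k)$ is locally constant for every smooth proper $X\to S$ of relative dimension $n$ with $S$ smooth over $W$ if and only if
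\[ i<p,\qquad\text{or}\qquad i>2n-p,\qquad\text{or}\qquad n\le p \]
(Corollary~\ref{ExactRange}). The new content is the existence, for every $p$, of a projective family of relative dimension $p+1$ over a smooth $W$-curve in which $b_p$ and $h^{p,0}$ both jump (Theorem~\ref{Main}). For this family, $R^{p+1}f_{0*}\Omega^\bullet_{X_0/S_0}$ has torsion, and the torsion in $H^{p+1}_{\crys}(X_s/W)$ depends on $s$ (Corollary~\ref{Torsion}).

We begin in \S\ref{ss:Constancy} by locating the possible jumps. Combining the argument of Deligne--Illusie with the $\Z/p$-grading of the de Rham complex due to Drinfeld and Bhatt--Lurie gives a criterion for constancy that applies in all degrees (Proposition~\ref{Criterion}). It shows, for instance, that $b_p$ can only jump at a fibre where $h^{p,0}$ and $h^{0,p+1}$ are both nonzero.

The example is built in three steps. In \S\ref{ss:Horizontal}, we start from the rank two bundle with connection $\cH$ on a Shimura curve $B$, with its Hodge line bundle $\omega\subset\cH$. Modulo $p$, the ample line bundle $\omega^p\subset\Sym^p\cH$ is horizontal. We realize $\Sym^p\cH$ inside the relative cohomology, in degree exactly $p$, of a torus bundle over an abelian scheme times projective spaces (Proposition~\ref{GMStructure}). In \S\ref{ss:Covers}, we pull this family back to cyclic covers of $B$ attached to a varying line bundle $L$. An extra class appears in degree $p$ when $L$ specializes to $\omega$ (Proposition~\ref{OpenJump}). The resulting varieties are not proper, but they have compactifications with small boundary, and in \S\ref{ss:Projective} we cut them down to projective ones.

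\begin{remark}[Earlier work]
Faltings \cite{Fal} obtained finer information on relative crystalline cohomology over a smooth $W$-scheme, again in a range of degrees below $p$, through the theory of Fontaine--Laffaille modules. For a single smooth proper scheme in mixed characteristic, de Rham cohomology modulo $p$ can be larger than the \'etale cohomology of the generic fibre; see \cite[\S 2]{BMS} and \cite{LL}. These results, like that of \cite{Pet}, compare two cohomology theories on one variety, whereas we compare the de Rham cohomology of two members of a family. We are not aware of a published example, in any degree, of a smooth proper family over a smooth $W$-scheme whose mod $p$ de Rham Betti numbers are not locally constant.
\end{remark}

\begin{remark}[Provenance of the ingredients]
The instability of $\Sym^pV$ caused by its subbundle $F^*V$ goes back to Gieseker \cite{Gie}, and this subbundle is also at the heart of \cite{Pet}. Our torus bundles are a concrete model for $\mu_p$-gerbes of $p$-th roots of line bundles. Replacing them by complete intersections is a variant of the method of Serre \cite{Ser}, in the form given to it by Antieau--Bhatt--Mathew \cite{ABM}. The description of differential forms on a cyclic cover is taken from \cite{EV}.
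\end{remark}

\begin{warning}
The hypothesis of liftability always concerns the whole family and its smooth base. It is much stronger than asking that each fibre lift to $W$, or that the family lift over a base which is merely flat over $W$.
\end{warning}

\section{A criterion for constancy}
\label{ss:Constancy}

In this section, we prove the positive half of our results. The input is the following refinement of the Deligne--Illusie decomposition. It is due to Drinfeld and to Bhatt--Lurie, who obtain it from the Sen operator on the Hodge--Tate stack (see \cite[\S 4.7]{APC} and \cite[Example 5.15, Remark 5.16]{BL}); see \cite[\S 5]{LM} for a treatment over perfect rings.

\begin{theorem}[The $\Z/p$-grading]
\label{Grading}
Let $R$ be a perfect $\F_p$-algebra, and let $Y$ be a smooth $W_2(R)$-scheme. In the derived category of sheaves of $R$-modules on $Y_0$, there is a decomposition $\Omega^\bullet_{Y_0/R}\simeq\bigoplus_{c\in\Z/p}K_c$ such that $\mathcal{H}^a(K_c)=0$ unless $a\equiv c \bmod p$.
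\end{theorem}

\begin{proposition}[Constancy in the absence of conjugate differentials]
\label{Criterion}
Let $S$ be a smooth $W_2$-scheme, let $X\to S$ be smooth and proper, and fix $s\in S_0(k)$ and $m\geq 0$. Assume that
\begin{itemize}
\item[$(\ast)$] $h^{a,b}(X_s)\cdot h^{a-jp,\,b+jp+1}(X_s)=0$ whenever $a+b\le m$ and $j\geq 1$.
\end{itemize}
Then the functions $b_i$ and $h^{a,i-a}$ are constant near $s$ for all $i\le m$.
\end{proposition}

\begin{proof}
We use the length argument of \cite[\S 4.1]{DI}. The functions in question are upper semicontinuous, so we must show that their values at $s$ are the generic ones. Choose a smooth curve in $S_0$ through $s$ that meets the locus where all of them take their generic values. It lifts to a smooth $W_2$-curve in $S$ near $s$, so we may assume that $R=\cO_{S_0,s}$ is a discrete valuation ring. Let $t$ be a uniformizer. Write $X_r$ for the base change of $X$ to $R_r=R/t^r$, and set
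\[ \phi_i(r)=\sum_{a+b=i}\length H^b(X_r,\Omega^a_{X_r/R_r}). \]

The Frobenius of $R_{pr}$ factors through a flat map $R_r\to R_{pr}$ of degree $p$. Hence the conjugate spectral sequence of $X_{pr}/R_{pr}$ has
\[ E_2^{b,a}=H^b(X_r,\Omega^a_{X_r/R_r})\otimes_{R_r}R_{pr}. \]
By d\'evissage, this term vanishes if $h^{a,b}(X_s)=0$. By smoothness, the faithfully flat map $R\to R_{\perf}$ lifts to a map $\cO_{S,s}\to W_2(R_{\perf})$. Apply Theorem~\ref{Grading} to the resulting base change of $X$, and reduce modulo $t^{pr}$. As the cohomology sheaves of the de Rham complex are flat over $R_{\perf}$, it follows that the only possibly nonzero differentials in our spectral sequence go from position $(b,a)$ to position $(b+jp+1,a-jp)$ with $j\geq1$. By $(\ast)$, none of them starts in total degree $\le m$. For $i\le m$, we therefore have
\[ p\,\phi_i(r)=\length H^i_{\dR}(X_{pr}/R_{pr})\le\phi_i(pr), \]
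the inequality coming from the Hodge--de Rham spectral sequence.

For a perfect complex $K$ over $R$, the length of $H^i(K\otimes^L_RR_r)$ is $r\cdot\mathrm{rank}\,H^i(K)+O(1)$. So the equality above shows that the generic values of $b_i$ and of $\sum_ah^{a,i-a}$ both equal $\lim_r\phi_i(r)/r$. The inequality shows that this limit is at least
\[ \phi_i(1)=\sum_a h^{a,i-a}(X_s)\geq b_i(X_s). \]
We conclude by semicontinuity.
\end{proof}

\begin{corollary}
\label{Constant}
Let $S$ be a smooth $W_2$-scheme, and let $X\to S$ be smooth and proper of relative dimension $n$.
\begin{enumerate}
\item The function $b_i$ is locally constant if $i<p$ or $i>2n-p$.
\item If $h^{a,b}(X_s)=0$ whenever $|a-b|>p$, then all Betti and Hodge numbers are constant near $s$. This applies to every $s$ if $n\le p$.
\end{enumerate}
\end{corollary}

\begin{proof}
Condition $(\ast)$ is automatic for $m=p-1$, which gives (1) by Poincar\'e duality. For (2), note that the values of $b-a$ for the two Hodge numbers in $(\ast)$ differ by at least $2p+1$.
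\end{proof}

\begin{remark}
Part (1) is the theorem of Deligne--Illusie, and it implies the constancy of all $b_i$ for $n\le p$ since the Euler characteristic is locally constant. Thus Corollary~\ref{ExactRange} does not depend on Theorem~\ref{Grading}.
\end{remark}

\section{A horizontal line bundle of positive degree}
\label{ss:Horizontal}

In this section, we construct a liftable family over a proper curve whose mod $p$ cohomology in degree $p$ contains an ample horizontal line bundle.

\begin{notation}[A Shimura curve]
Fix a maximal order $\cO_{\mathbf{D}}$ in an indefinite quaternion division algebra $\mathbf{D}$ over $\mathbf{Q}$ that is split at $p$. Abelian surfaces with an action of $\cO_{\mathbf{D}}$ and a sufficiently fine level structure prime to $p$ have a fine moduli scheme, which is a smooth projective curve over $W$. The universal surface has a principal polarization whose Rosati involution preserves $\cO_{\mathbf{D}}$; see \cite{Buz} for these facts. Let $B$ be a connected component of this curve, and let $A\to B$ be the universal surface. Its Hodge bundle has positive degree, as the family is not isotrivial in characteristic $0$.
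\end{notation}

\begin{lemma}
\label{RankTwo}
There exist a rank two bundle with connection $\cH$ on $B$, a line subbundle $\omega\subset\cH$ of degree $d>0$, and a horizontal generator $\delta$ of $\wedge^2\cH=\ker(\cH\otimes\cH\to\Sym^2\cH)$ with the following properties:
\begin{enumerate}
\item There is a horizontal isomorphism $\mathcal{H}^1_{\dR}(A/B)\simeq\cH\oplus\cH$ carrying the Hodge bundle to $\omega\oplus\omega$.
\item There is a line bundle $P$ on $A\times_BA$ with $[\nu]^*P\simeq P^{\nu^2}$ for all $\nu\in\Z$ whose relative de Rham Chern class is congruent to $\delta$ modulo $p$. Here $\cH\otimes\cH$ is embedded in $\mathcal{H}^2_{\dR}(A\times_BA/B)$ through the first summand in (1) and the K\"unneth formula.
\end{enumerate}
Moreover, the genus of $B$ is at least $2$.
\end{lemma}

\begin{proof}
The action of $\cO_{\mathbf{D}}\otimes\Z_p\simeq M_2(\Z_p)$ gives a decomposition $\mathcal{H}^1_{\dR}(A/B)\simeq\cH\otimes_{\Z_p}\Z_p^2$ compatible with the connection and the Hodge filtration. This defines $\cH$ and $\omega$, and proves (1).

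Let $P'$ be the Poincar\'e bundle on $A\times_BA$ given by the principal polarization. Its Chern class is a perfect horizontal tensor $c\in\mathrm{Fil}^1(\mathcal{H}^1_{\dR}(A/B)^{\otimes2})$. The action of an element of $\cO_{\mathbf{D}}$ on one factor of $c$ agrees with that of its Rosati adjoint on the other. Every anti-automorphism of $M_2(\Z_p)$ is adjunction with respect to a perfect pairing, so $c=\delta\otimes\beta$ for perfect tensors $\delta\in\cH\otimes\cH$ and $\beta\in\Z_p^2\otimes\Z_p^2$. For $\alpha\in\cO_{\mathbf{D}}$, the Chern class of $(1\times\alpha)^*P'$ is $\delta\otimes(1\otimes\alpha)\beta$. As $\beta$ is perfect, we can choose $\alpha$ with $(1\otimes\alpha)\beta\equiv e_1\otimes e_1\bmod p$. Then $P=(1\times\alpha)^*P'$ satisfies (2), by the bilinearity of $P'$.

It remains to see that $\delta$ maps to $0$ in $\Sym^2\cH$; being perfect, it then generates $\wedge^2\cH$. We can check this at the generic point of $B$, which has characteristic $0$. Let $v$ be a generator of $\omega$ there, and let $u=\nabla_\partial v$ for a nonzero vector field $\partial$. Since $d\neq0$, the line bundle $\omega$ is not horizontal, so $v,u$ is a basis. The image of $\delta$ lies in $\mathrm{Fil}^1$, and so has the form $xv^2+yuv$. Its derivative vanishes. The coefficient of $u^2$ in the derivative gives $y=0$, and then the coefficient of $uv$ gives $2x=0$. Finally, the Kodaira--Spencer map $\omega^2\to\Omega^1_{B/W}$ is nonzero, so $\deg\Omega^1_{B/W}\geq2d>0$.
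\end{proof}

Now $\cH^{\otimes p}$ occurs in the degree $p$ cohomology of the fibre power $A^p$, and $\Sym^p\cH$ is its quotient by multiples of Chern classes. We kill these classes by passing to a torus bundle. The projective spaces in the next construction do not affect the Chern classes modulo $p$. Their role is to make the torus bundle close to proper.

\begin{construction}[The torus bundle]
\label{TorusBundle}
Let $\Pi=(\PP^{p+2}_W\times\PP^{p+2}_W)^{p-1}$ and $Z=A^p\times_W\Pi$. For $1\le i\le p-1$, set
\[ Q_i=\mathrm{pr}_{i,i+1}^*P\boxtimes\cO_i(p,-p), \]
where $\cO_i(p,-p)$ is pulled back from the $i$-th copy of $\PP^{p+2}\times\PP^{p+2}$. Let $q:U\to Z$ be the $\mathbf{G}_m^{p-1}$-torsor of trivializations of $Q_1,\dots,Q_{p-1}$.

The complex $q_*\Omega^\bullet_{U_0/B_0}$ is graded by $\Z^{p-1}$, and we write $\tOmega^\bullet_{Z_0/B_0}$ for its part of weight $0$. Locally it is $\Omega^\bullet_{Z_0/B_0}\otimes\wedge^*(\epsilon_1,\dots,\epsilon_{p-1})$, where $\epsilon_i=d\log t_i$ for fibre coordinates $t_i$. We use the same notation for absolute forms, and after any base change on $B_0$. Writing $g:Z_0\to B_0$ for the projection, set
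\[ \cG^b=R^bg_*\tOmega^\bullet_{Z_0/B_0}. \]
This is a coherent sheaf on $B_0$. It carries a Gauss--Manin connection, defined as in \cite{KO} by the boundary map of the exact sequence
\begin{equation}
\label{eq:KO}
0\to g^*\Omega^1_{B_0}\otimes\tOmega^{\bullet-1}_{Z_0/B_0}\to\tOmega^\bullet_{Z_0}\to\tOmega^\bullet_{Z_0/B_0}\to0.
\end{equation}
\end{construction}

From now on, $\cH$ and $\omega$ denote the reductions of these bundles modulo $p$. The $p$-th power of a line bundle on $B_0$ is always given its canonical connection, for which $p$-th powers of sections are horizontal.

\begin{proposition}[The Gauss--Manin sheaves of the torus bundle]
\label{GMStructure}
\leavevmode
\begin{enumerate}
\item The sheaf $\cG^b$ is an iterated extension of line bundles $\omega^j$ with $|j|\le b$.
\item There is a horizontal injection $\omega^p\to\cG^p$.
\end{enumerate}
\end{proposition}

\begin{proof}
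Filter $\tOmega^\bullet_{Z_0/B_0}$ by the number of factors $\epsilon_i$. This gives a multiplicative spectral sequence converging to $\cG^*$, whose first page is
\[ \bigoplus_{j\geq0}\ \bigoplus_{l=0}^{p-1}\mathcal{H}^j_{\dR}(Z_0/B_0)\otimes\wedge^l(\epsilon_1,\dots,\epsilon_{p-1}), \]
and whose $r$-th differential goes from position $(j,l)$ to position $(j+r+1,l-r)$. Up to sign, $d_1\epsilon_i$ is the Chern class of $Q_i$. Since $\cO_i(p,-p)$ is a $p$-th power, this class is $\delta_i:=\mathrm{pr}_{i,i+1}^*\delta$. So the first page is the Koszul complex of $\delta_1,\dots,\delta_{p-1}$.

We claim that $d_r=0$ for $r\geq2$. This is clear for $r\geq p$. Choose a positive integer $\nu$ generating $\F_p^*$. Consider the endomorphism of $Z_0$ over $B_0$ that is multiplication by $\nu$ on $A_0^p$ and raises all homogeneous coordinates on $\Pi_0$ to the power $\nu^2$. It pulls $Q_i$ back to $Q_i^{\nu^2}$, so it lifts to an endomorphism of $U_0$ compatible with the $\nu^2$-th power map of the torus. This lift acts on the spectral sequence, and its action in position $(j,l)$ is the scalar $\nu^{j+2l}$. Hence $(\nu^{r-1}-1)d_r=0$, which proves the claim for $2\le r\le p-1$. Thus $\cG^b$ has a filtration whose associated graded is the Koszul homology in total degree $b$.

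The algebra $\mathcal{H}^*_{\dR}(Z_0/B_0)$ is $\wedge^*(\cH^{\oplus2p})\otimes H^*_{\dR}(\Pi_0/k)$. The triple $(\cH,\omega,\delta)$ defines a torsor under a Borel subgroup of $\mathrm{SL}_2$, and the Koszul complex is obtained by twisting a complex of representations of $\mathrm{SL}_2$ by this torsor. In total degree $b$, the weights of these representations lie in $[-b,b]$. Twisting is exact, so this proves (1).

For (2), the pullback map $\mathcal{H}^p_{\dR}(Z_0/B_0)\to\cG^p$ is horizontal, and by the claim its kernel is the degree $p$ part of the ideal $(\delta_1,\dots,\delta_{p-1})$. This ideal is homogeneous for the multigrading by the $2p$ copies of $\cH$ and by the degree on $\Pi_0$. Consider the multigraded piece $\cH^{\otimes p}$ formed from the first copy of $\cH$ on each factor of $A^p$. It meets the ideal in
\[ \sum_{i=1}^{p-1}\cH^{\otimes(i-1)}\otimes\delta\otimes\cH^{\otimes(p-i-1)}, \]
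so we obtain a horizontal injection $\Sym^p\cH\to\cG^p$. For a local generator $v$ of $\omega$, we have $\nabla(v^p)=pv^{p-1}\nabla v=0$ in $\Sym^p\cH$, which gives (2).
\end{proof}

To treat $h^{p,0}$ as well, we record the analogous statement for Hodge cohomology.

\begin{lemma}
\label{HodgeStructure}
The sheaf $g_*\tOmega^p_{Z_0/B_0}$ is an iterated extension of subsheaves of the line bundles $\omega^j$ with $0\le j\le p$. It contains a copy of $\omega^p$ that is killed by the boundary map
\[ g_*\tOmega^p_{Z_0/B_0}\to\Omega^1_{B_0}\otimes R^1g_*\tOmega^{p-1}_{Z_0/B_0} \]
coming from the degree $p$ terms of \eqref{eq:KO}.
\end{lemma}

\begin{proof}
The first assertion follows from the filtration by the number of $\epsilon_i$, since $g_*\Omega^j_{Z_0/B_0}$ is a direct sum of copies of $\omega^j$. For the second, choose a local basis $v,u$ of $\cH$ with $v\in\omega$ and $\delta=v\otimes u-u\otimes v$. Write $v_i\in g_*\Omega^1_{Z_0/B_0}$ and $u_i\in R^1g_*\cO_{Z_0}$ for the corresponding classes on the $i$-th factor of $A^p$. The forms $v_1\cdots v_p$ span a copy of $\omega^p$. By the Leibniz rule, the boundary of $v_1\cdots v_p$ is a multiple of the image of
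\[ \sum_{i=1}^pv_1\cdots v_{i-1}u_iv_{i+1}\cdots v_p\in R^1g_*\Omega^{p-1}_{Z_0/B_0}. \]
The Chern class $v_iu_{i+1}-u_iv_{i+1}$ of $Q_i$ maps to zero in $R^1g_*\tOmega^1_{Z_0/B_0}$. Hence the $p$ terms of this sum have the same image in $R^1g_*\tOmega^{p-1}_{Z_0/B_0}$, and the sum maps to zero.
\end{proof}

\section{Cyclic covers of the base}
\label{ss:Covers}

In this section, we convert the horizontal line bundle of Proposition~\ref{GMStructure} into a jump of cohomology in a family of quasi-projective varieties.

\begin{construction}[The family of covers]
\label{Covers}
Choose an integer $N>p$ prime to $p$. We take it large enough that the following hold for every line bundle $L$ of degree $d$ on $B_0$, where $M=\Omega^1_{B_0}\otimes L^{N-p}$:
\begin{itemize}
\item $L^N$ is very ample, and $H^1(B_0,L^N)=0$.
\item $H^1(B_0,\cG^b\otimes M)=0$ for all $b$, and $H^1(B_0,g_*\tOmega^{p-1}_{Z_0/B_0}\otimes M)=0$.
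\end{itemize}
This is possible because $d>0$, and only finitely many nonzero coherent sheaves are involved.

Fix a Poincar\'e bundle on $B\times_W\Pic^d_{B/W}$. Let $S'$ be the $W$-scheme of pairs $(L,\sigma)$, where $L\in\Pic^d_{B/W}$ and $\sigma$ is a section of $L^N$ whose zero scheme $D$ is finite \'etale. It is open in a vector bundle over $\Pic^d_{B/W}$. So it is smooth and quasi-projective over $W$, and $S'_0$ is irreducible and surjects onto $\Pic^d_{B_0}$. Extracting an $N$-th root of $\sigma$ gives a $\mu_N$-cover $C\to B\times_WS'$, and $C\to S'$ is a smooth projective family of connected curves. For $s\in S'_0(k)$, set $Z_s=C_s\times_{B_0}Z_0$ and $U_s=C_s\times_{B_0}U_0$.
\end{construction}

\begin{lemma}
\label{WeightZero}
For $b\le p+1$, we have
\[ H^b(U_s,\Omega^a_{U_s})=H^b(Z_s,\tOmega^a_{Z_s})\qquad\text{and}\qquad H^b_{\dR}(U_s/k)=H^b(Z_s,\tOmega^\bullet_{Z_s}). \]
\end{lemma}

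\begin{proof}
The de Rham differential preserves weights, so it is enough to show that the parts of nonzero weight in $q_*\Omega^a_{U_s}$ have no cohomology in degrees $\le p+1$. Such a part is an iterated extension of sheaves $\Omega^{a'}_{Z_s}\otimes\bigotimes_iQ_i^{w_i}$ with some $w_i\neq0$. Each of these is a direct sum of external tensor products in which one factor is $\Omega^j_{\PP^{p+2}}(-e)$ with $e>0$. This factor only has cohomology in degree $p+2$, so we conclude by the K\"unneth formula.
\end{proof}

\begin{proposition}[A jump for open varieties]
\label{OpenJump}
Let $s_0\in S'_0(k)$ be a point with $L\simeq\omega$, and let $s_1\in S'_0(k)$ be a general point. Then
\[ b_p(U_{s_0})>b_p(U_{s_1})\qquad\text{and}\qquad h^{p,0}(U_{s_0})>h^{p,0}(U_{s_1}), \]
and these numbers are finite.
\end{proposition}

\begin{proof}
By Lemma~\ref{WeightZero}, we may work with $\tOmega^\bullet_{Z_s}$ and $\tOmega^p_{Z_s}$ on the proper varieties $Z_s$. Their cohomology is computed by the fibres of perfect complexes on $S'_0$, which split under the action of $\mu_N$. The dimension of each eigenspace is therefore upper semicontinuous, and it suffices to find one eigenspace whose dimension is larger at $s_0$ than at $s_1$. As $B$ has positive genus, we have $L^p\not\simeq\omega^p$ at $s_1$.

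Fix $s=(L,\sigma)$. Locally on $B_0$, the cover $C_s$ is obtained by adjoining an $N$-th root $z$ of an equation for $D$, and $z$ generates the summand $L^{-1}$ of its structure sheaf. Let $K^\bullet$ be the eigenspace containing $z^p$ in the pushforward of $\tOmega^\bullet_{Z_s}$ to $Z_0$. As $0<p<N$, we have
\[ K^\bullet=\tOmega^\bullet_{Z_0}(\log g^{-1}D)\otimes g^*L^{-p} \]
by the usual local calculation \cite[\S 3]{EV}. The differential is given by $d(z^p\eta)=z^pd\eta$, so it uses the canonical connection on $L^{-p}$. Since $\Omega^1_{B_0}(D)\otimes L^{-p}=M$, there is an exact sequence
\begin{equation}
\label{eq:Eigen}
0\to\tOmega^{\bullet-1}_{Z_0/B_0}\otimes g^*M\to K^\bullet\to\tOmega^\bullet_{Z_0/B_0}\otimes g^*L^{-p}\to0.
\end{equation}
It is the pushout of the twist of \eqref{eq:KO} by $L^{-p}$ along $\Omega^1_{B_0}\subset\Omega^1_{B_0}(D)$.

Write $K'$ and $K''$ for the first and last terms of \eqref{eq:Eigen}. As $B_0$ is a curve, the Leray spectral sequence and the choice of $N$ give $H^{b+1}(Z_0,K')=H^0(B_0,\cG^b\otimes M)$, as well as exact sequences
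\[ 0\to H^1(B_0,\cG^{b-1}\otimes L^{-p})\to H^b(Z_0,K'')\to H^0(B_0,\cG^b\otimes L^{-p})\to0. \]
By functoriality of the edge maps, the boundary map $H^b(Z_0,K'')\to H^{b+1}(Z_0,K')$ is the surjection above followed by the connection on $\cG^b\otimes L^{-p}$. Now $H^0(B_0,\cG^{p-1}\otimes L^{-p})=0$ for degree reasons, by Proposition~\ref{GMStructure} (1). The long exact sequence of \eqref{eq:Eigen} then yields
\[ \dim H^p(Z_0,K^\bullet)=\chi(\cG^{p-1}\otimes M)-\chi(\cG^{p-1}\otimes L^{-p})+\dim H^0(B_0,\cG^p\otimes L^{-p})^{\nabla=0}. \]
The two Euler characteristics do not depend on $s$. By Proposition~\ref{GMStructure} (1), the last term vanishes if $L^p\not\simeq\omega^p$. By Proposition~\ref{GMStructure} (2), it is positive if $L\simeq\omega$. This proves the first inequality.

In the same way, the degree $p$ terms of \eqref{eq:Eigen} show that $\dim H^0(Z_0,K^p)$ is the sum of the constant $\chi(g_*\tOmega^{p-1}_{Z_0/B_0}\otimes M)$ and the dimension of
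\[ \ker\Big(H^0(B_0,g_*\tOmega^p_{Z_0/B_0}\otimes L^{-p})\to H^0(B_0,R^1g_*\tOmega^{p-1}_{Z_0/B_0}\otimes M)\Big). \]
By Lemma~\ref{HodgeStructure}, this kernel is zero if $L^p\not\simeq\omega^p$ and nonzero if $L\simeq\omega$.
\end{proof}

\section{Projective examples}
\label{ss:Projective}

In this section, we replace the varieties $U_s$ by projective complete intersections and deduce the main results. This needs a weak Lefschetz theorem for open varieties with small boundary. We give the empty scheme dimension $-1$.

\begin{lemma}[Hypersurface sections of large degree]
\label{Lefschetz}
Let $\overline{V}\subset\PP^r_k$ be a closed subscheme, and let $V\subset\overline{V}$ be a smooth open subscheme of pure dimension $n\geq p+2$ with $\dim(\overline{V}\setminus V)\le n-p-3$. For $e\gg0$, let $Y\subset V$ be a smooth divisor cut out by a hypersurface of degree $e$. Then the restriction maps
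\[ H^b(V,\Omega^a_V)\to H^b(Y,\Omega^a_Y)\qquad\text{and}\qquad H^i_{\dR}(V/k)\to H^i_{\dR}(Y/k) \]
are isomorphisms for $a+b\le p$ and for $i\le p$.
\end{lemma}

\begin{proof}
We use the following case of Grothendieck's finiteness theorem \cite[VIII, Corollaire 2.3]{SGA2}: if $V'$ is a smooth open subscheme of pure dimension $n'$ in an affine $k$-scheme $\mathrm{Spec}(R)$ of finite type, and the complement has dimension $\le n'-c$, then the cohomology of a vector bundle on $V'$ is finitely generated over $R$ in degrees $\le c-2$. Apply this to the cone over $V$ inside the affine cone over $\overline{V}$, with $c=p+3$. For a vector bundle $\cF$ on $V$ and $b\le p+1$, we find that the graded module $\bigoplus_{e\in\Z}H^b(V,\cF(e))$ is finitely generated, and so vanishes in very negative degrees. For $e\gg0$, we thus have
\[ H^b(V,\Omega^a_V(-je))=0\qquad\text{for all $a$, all $j\geq1$ and all $b\le p+1$.} \]
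It follows that $H^b(Y,\Omega^a_V|_Y(-je))=0$ for $j\geq 1$ and $b\le p$. Induction on $a$, using the exact sequences
\[ 0\to\Omega^{a-1}_Y(-e)\to\Omega^a_V|_Y\to\Omega^a_Y\to0, \]
then gives $H^b(Y,\Omega^a_Y(-je))=0$ for $j\geq1$ and $a+b\le p$. The kernel $I^a$ of $\Omega^a_V\to\Omega^a_Y$ is an extension of $\Omega^{a-1}_Y(-e)$ by $\Omega^a_V(-e)$, so $H^b(V,I^a)=0$ for $a+b\le p+1$. Hence also $H^i(V,I^\bullet)=0$ for $i\le p+1$, and both assertions follow.
\end{proof}

\begin{theorem}[Jumping in a family over $W$]
\label{Main}
For every prime $p$, there exist an irreducible smooth $W$-scheme $S$ of relative dimension $1$ with $S_0$ irreducible, a smooth projective morphism $f:X\to S$ of relative dimension $p+1$ with geometrically connected fibres, and points $s_0,s_1\in S_0(k)$ such that
\[ b_p(X_{s_0})>b_p(X_{s_1})\qquad\text{and}\qquad h^{p,0}(X_{s_0})>h^{p,0}(X_{s_1}). \]
\end{theorem}

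\begin{proof}
We first compactify $U$. Embed $\PP^{p+2}_W$ by the sections of $\cO(p)$ in the space of lines in a free $W$-module $E$. Let $J_i\to A^p$ be the fibrewise join of the two resulting copies of $\PP^{p+2}$ inside the bundle of lines in $E\oplus(E\otimes\mathrm{pr}_{i,i+1}^*P)$. A point of $J_i$ outside these two copies is a point of $A^p\times\PP^{p+2}\times\PP^{p+2}$ together with an isomorphism between the fibres of $\cO(-p,0)$ and $\mathrm{pr}_{i,i+1}^*P\boxtimes\cO(0,-p)$ there, that is, a trivialization of the fibre of $Q_i$. So the fibre product $\overline{U}$ of the $J_i$ over $A^p$ is projective over $A^p$, and it contains $U$ as an open subscheme. The join has relative dimension $2p+5$, so $\overline{U}\setminus U$ has codimension $p+3$ in every fibre.

Choose $s_0,s_1$ as in Proposition~\ref{OpenJump}, and an affine open subscheme of $S'$ containing both. By Bertini's theorem, the two points lie on a smooth irreducible complete intersection curve in its special fibre. Lifting the equations of this curve and shrinking gives an irreducible smooth affine $W$-curve $S\subset S'$ containing $s_0$ and $s_1$, with $S_0$ irreducible. Let $C_S$ be the restriction of $C$ to $S$, and choose a closed embedding $C_S\times_B\overline{U}\subset\PP^r_S$.

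We now choose hypersurfaces in $\PP^r_k$ one at a time, each general and of sufficiently large degree for both of the fibres over $s_0$ and $s_1$. By Bertini's theorem, the successive sections of $U_{s_0}$ and $U_{s_1}$ are smooth. At each step, the dimension of the boundary drops by one as long as the boundary is nonempty. So Lemma~\ref{Lefschetz} applies at every step until we reach dimension $p+1$, at which point the boundary is empty. Lift the hypersurfaces to $W$, and let $X$ be their common intersection with $C_S\times_B\overline{U}$. Then $X$ is projective over $S$. By the Jacobian criterion, it is smooth of relative dimension $p+1$ along the fibres over $s_0$ and $s_1$, and hence everywhere after shrinking $S$ around these points. Lemma~\ref{Lefschetz} and Proposition~\ref{OpenJump} give the two inequalities. Finally, $h^{0,0}(X_{s_0})=1$ by Lemmas~\ref{Lefschetz} and \ref{WeightZero}, so the fibres are geometrically connected.
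\end{proof}

\begin{corollary}[The exact range of constancy]
\label{ExactRange}
For integers $n,i\geq0$, the following are equivalent:
\begin{enumerate}
\item $i<p$, or $i>2n-p$, or $n\le p$.
\item The function $b_i$ is locally constant on $S_0(k)$ for every smooth proper $X\to S$ of relative dimension $n$ with $S$ smooth over $W_2$.
\item The function $b_i$ is locally constant on $S_0(k)$ for every smooth projective $X\to S$ of relative dimension $n$ with $S$ a smooth $W$-curve.
\end{enumerate}
\end{corollary}

\begin{proof}
Corollary~\ref{Constant} shows that (1) implies (2), which implies (3). Suppose that (1) fails, so $n\geq p+1$ and $p\le i\le2n-p$. Take the family of Theorem~\ref{Main}, and let $c=b_p(X_{s_0})-b_p(X_{s_1})>0$. By Poincar\'e duality, $b_{p+2}$ also jumps by $c$. The Betti numbers in degrees outside $[p,p+2]$ are constant, as is the Euler characteristic, so $b_{p+1}$ jumps by $2c$. By the K\"unneth formula, $b_i$ is not constant in the family $X\times_W\PP^{n-p-1}_W$.
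\end{proof}

\begin{corollary}[Gauss--Manin sheaves and crystalline torsion]
\label{Torsion}
For the family of Theorem~\ref{Main}:
\begin{enumerate}
\item The sheaf $R^if_{0*}\Omega^\bullet_{X_0/S_0}$ is locally free for $i\le p$, and has nonzero torsion at $s_0$ for $i=p+1$.
\item We have $\dim_kH^{p+1}_{\crys}(X_{s_0}/W)[p]>\dim_kH^{p+1}_{\crys}(X_{s_1}/W)[p]$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $K$ be a perfect complex over a discrete valuation ring with residue field $k$. Write $r_i$ for the rank of $H^i(K)$, and $\tau_i$ for the minimal number of generators of its torsion submodule. Then
\[ \dim H^i(K\otimes^Lk)=r_i+\tau_i+\tau_{i+1}. \]
We apply this to the stalk of $Rf_{0*}\Omega^\bullet_{X_0/S_0}$ at $s$, and to $R\Gamma_{\crys}(X_s/W)$. In both cases, the left side is $b_i(X_s)$, and $r_i$ does not depend on $s$; in the second case, $r_i$ is a Betti number of the fibres of $f$ in characteristic $0$. Since $b_i$ is constant for $i<p$, induction shows that $\tau_i$ is constant for $i\le p$. In the first case, this constant is $0$, as one sees at a general point. The jump of $b_p$ is therefore a jump of $\tau_{p+1}$.
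\end{proof}

\begin{remark}
Lifting $s_0$ and $s_1$ to $S(W)$ gives two smooth projective $W$-schemes in one connected family. For any embedding $W\to\mathbf{C}$, the associated complex manifolds are diffeomorphic. By Corollary~\ref{Torsion} (2), the integral de Rham cohomology groups of the two schemes in degree $p+1$ are nevertheless not isomorphic as $W$-modules.
\end{remark}

Proposition~\ref{Criterion} traces a jump of $b_p$ to a conjugate differential over an infinitesimal neighbourhood of $s_0$. It does not say whether that differential is visible on a single fibre, which leaves the following:

\begin{question}
Can $b_p$ jump in a family over a smooth $W$-scheme if the Hodge--de Rham spectral sequence of every fibre degenerates?
\end{question}

\end{document}
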